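\documentclass[12pt,a4paper,reqno]{article}

\usepackage{indentfirst}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{algo}[theorem]{Algorithm}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\lr}{\leftrightarrow}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\cp}{cap}

\begin{document}

\title{Noise sensitivity and percolation on arbitrary Voronoi tessellations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study percolation at $p=1/2$ on an arbitrary planar Voronoi tessellation, and more generally on an arbitrary triangulated disc. We assume no symmetry, no randomness of the tessellation and no bound on the degrees. We show that a non-degenerate crossing event on which no cell has influence larger than $m$ is sensitive to noise of strength $m^c$, and has a threshold window of width $O(m^c)$, where $c>0$ is universal. This is an exponential improvement on what general theorems for Boolean functions can give. The proof rests on a substitute for Russo--Seymour--Welsh theory that holds on every triangulation.
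\end{abstract}

\section{Introduction}

Much of the theory of Boolean functions $f:\{0,1\}^V\to\{0,1\}$ concerns functions that depend little on each single variable. Let $\PP_p$ denote product measure with density $p$, and write $\PP=\PP_{1/2}$. The {\bf influence} $\Inf_v(f)$ is the $\PP$-probability that changing the bit at $v$ changes the value of $f$. Throughout we let
$$
m:=\max_{v\in V}\Inf_v(f)\qquad\text{and}\qquad\sigma:=\var(f).
$$

One consequence of small influences is a sharp threshold. By work of Kahn, Kalai and Linial~\cite{kkl} and Talagrand~\cite{tal},
\begin{equation}\label{eq:kkl}
\sum_{v\in V}\Inf_v(f)\ge c\,\sigma\log(1/m).
\end{equation}
For monotone $f$, the left-hand side is the slope of $p\mapsto\PP_p[f=1]$ at $1/2$.

A related phenomenon is noise sensitivity, which goes back to Benjamini, Kalai and Schramm~\cite{bks}. Let $\omega$ have law $\PP$, and let $\omega^\epsilon$ be the result of refreshing each bit independently with probability $\epsilon$. One asks how small $\epsilon$ may be for
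$$
\mathcal C_\epsilon(f):=\EE[f(\omega)f(\omega^\epsilon)]-\EE[f(\omega)]^2
$$
to be close to zero. The tribes function shows that no general theorem can do better than a logarithm in either problem. It attains~\eqref{eq:kkl} up to a constant, and is unaffected by noise $\epsilon\ll1/\log(1/m)$.

Crossing events in planar percolation are known to behave far better. Polynomial bounds were obtained for lattice models by Schramm and Steif~\cite{ss}, and sharp ones by Garban, Pete and Schramm~\cite{gps}; see also~\cite{tv}. For Poisson Voronoi percolation, polynomial bounds are due to Ahlberg, Griffiths, Morris and Tassion~\cite{agmt} and Ahlberg and Baldasso~\cite{ab}. Sharp bounds are due to Vanneuville~\cite{van} and Bhattacharjee, Peccati and Yogeshwaran~\cite{bpy}, and a proof of Cardy's formula has recently been announced~\cite{oai}. These bounds all begin with Russo--Seymour--Welsh (RSW) estimates, which are derived from the symmetries of the model~\cite{tassion,kst}.

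In this paper we remove the symmetries, along with every other assumption on the tessellation. We prove that the logarithm can be replaced by a power for \emph{every} Voronoi tessellation, and indeed for the game of Hex played on any board.

\bigskip

{\bf Description of the model.} Fix a finite set of points in $\RR^2$ and a rectangle $R$, in general position. Colour each Voronoi cell blue with probability $p$ and red otherwise, independently. The cells that meet $R$ form a graph of the following kind.

A {\bf board} is a finite connected plane graph $D$ in which every bounded face is a triangle. Multiple edges are allowed, but loops are not. Walking once around the unbounded face, we meet a cyclic sequence of {\bf positions}; one vertex may occupy several of them. An {\bf arc} is a non-empty interval of positions, and we use the same symbol for its set of vertices. A {\bf quad} is a board whose boundary walk has been cut, at four not necessarily distinct positions, into four {\bf sides}: top, left, bottom and right. Consecutive sides share their end position.

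The {\bf crossing function} $f$ of a quad indicates that some path of blue vertices joins the left side to the right side. A blue {\bf arm} from a vertex $v$ to a set $A$ is a path from $v$ to $A$ whose vertices other than $v$ are blue. We write $\alpha(v,A)$ for the $\PP$-probability that such an arm exists. Red arms have the same probability.

\bigskip

{\bf Description of results.} In the statements below, $f$ is the crossing function of an arbitrary quad. The letters $c$ and $C$ denote positive absolute constants, whose values may change from line to line. We begin with noise sensitivity.

\begin{theorem}\label{thm:ns}
For every quad and every $\epsilon\in(0,1]$,
$$
\mathcal C_\epsilon(f)\le C\,m^c\,\epsilon^{-2}.
$$
\end{theorem}

Thus any sequence of crossing events with $m\to0$ decorrelates already at $\epsilon=m^{c/3}$. The condition $m\to0$ is necessary, since $\mathcal C_\epsilon(f)\ge(1-\epsilon)m^2/4$ for every monotone $f$. Our second theorem is the corresponding improvement of~\eqref{eq:kkl}, together with a polynomial bound on the threshold window.

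\begin{theorem}\label{thm:tw}
For every quad and every $s\in(0,1/2]$,
$$
\sum_{v}\Inf_v(f)\ge c\,\sigma^2m^{-c}
\quad\text{and}\quad
\PP_{1/2-s}[f=1]+\PP_{1/2+s}[f=0]\le\frac{C\,m^c}{s^2\sigma^2}.
$$
\end{theorem}

Planarity alone does not suffice for these results. The tribes function is itself the crossing function of a plane graph, consisting of many parallel paths.

Both theorems come from a polynomial one-arm estimate. A general board has no length scale, and the maximal influence takes the place of the mesh size.

\begin{theorem}\label{thm:arm}
For every quad, with sides $A_1,\dots,A_4$, and every vertex $v$,
$$
\prod_{i=1}^4\alpha(v,A_i)\le C\,m^c.
$$
\end{theorem}

The same method yields another standard consequence of RSW theory, namely that one crossing leaves room for many.

\begin{theorem}\label{thm:many}
For every $k\ge1$ there is $C_k<\infty$ such that, for every quad,
$$
\PP[\text{there are $k$ vertex-disjoint blue crossings}]\ge\sigma^{C_k}-m^c\sigma^{-C_k}.
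$$
\end{theorem}

\bigskip

{\bf Open problems.} Our results reduce polynomial noise sensitivity and polynomial thresholds to a bound on the influence of one cell. We do not derive such a bound from the Euclidean geometry of the tessellation. That problem is related to conjectures of Benjamini~\cite{ben} on square tilings and circle packings; see also Peled~\cite{peled}.

The exponent produced by our proof is very small, and it would be interesting to find the best one. One may also ask for an exact criterion. Is it true, on all boards, that noise $\epsilon$ decorrelates a crossing as soon as the set of pivotal vertices is likely to be either empty or much larger than $1/\epsilon$?

\bigskip

{\bf Proof overview.} As in~\cite{ss,ab}, we look for an algorithm with low revealment. The difficulty lies in Theorem~\ref{thm:arm}, which asks us to turn a lower bound on one arm into a lower bound on four alternating arms, with a polynomial loss and without any annuli to work in.

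Single vertices may be bottlenecks, so we allow the arms to share the vertices of a deterministic set $X$, at a price of $2^{-|X|}$. The main step is to show that one arm is then polynomially comparable to $k$ disjoint arms of the same colour. We prove this by induction on the board. In each step we reveal a region which blocks the single arm with probability bounded below, and which costs the $k$ arms only a constant factor. Such a region exists due to a Ramsey-type property of boards: among sufficiently many boundary arcs, two are poorly connected once at most one vertex is removed.

Several ingredients are borrowed. Lemma~\ref{lem:bin} is a version of the colour switching of Aizenman, Duplantier and Aharony~\cite{ada} and Smirnov~\cite{smirnov}, and the connectivity argument in Lemma~\ref{lem:wall} is Tim\'ar's~\cite{timar}. The uniqueness of a vertex with many alternating arms was exploited by Kesten, Sidoravicius and Zhang~\cite{ksz}. The use of Reimer's theorem to compare arms of one colour with arms of two colours is due to Beffara and Nolin~\cite{bn}.

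\bigskip

{\bf Structure of the paper.} Section~\ref{sec:bool} collects the results on Boolean functions that we use. Section~\ref{sec:boards} contains the topology of boards and the colour switching lemma. The Ramsey-type property is proved in Section~\ref{sec:sep}, and the comparison of one arm with many in Section~\ref{sec:many}. In Section~\ref{sec:alg} we prove Theorem~\ref{thm:arm} and bound the revealment of an algorithm. Theorems~\ref{thm:ns} and~\ref{thm:tw} follow in Section~\ref{sec:ns}, and Theorem~\ref{thm:many} in Section~\ref{sec:disj}.

\section{Tools for Boolean functions}\label{sec:bool}

\subsection{Correlation inequalities}

Harris' inequality says that increasing events are positively correlated under product measure, and so are decreasing events. Write $F\,\square\,G$ for the event that $F$ and $G$ are guaranteed by the colours on two disjoint sets of vertices. Write $\overline G$ for the image of $G$ when all colours are reversed. Reimer~\cite{reimer} proved that, for all events $F$ and $G$,
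\begin{align}
\PP[F\,\square\,G]&\le\PP[F]\,\PP[G],\label{eq:bkr}\\
\PP[F\,\square\,G]&\le\PP[F\cap\overline G].\label{eq:flip}
\end{align}
By iteration, \eqref{eq:bkr} extends to any number of events with pairwise disjoint witnesses.

\subsection{Influences and revealment}

Let $W_j:=\sum_{|S|=j}\hat f(S)^2$ be the Fourier--Walsh weight of $f$ at level $j$. We recall the standard identities
\begin{equation}\label{eq:fourier}
\sigma=\sum_{j\ge1}W_j,\qquad
\mathcal C_\epsilon(f)=\sum_{j\ge1}(1-\epsilon)^jW_j,\qquad
\sum_v\Inf_v(f)=4\sum_{j\ge1}jW_j.
\end{equation}
A randomized algorithm reads bits one at a time, choosing each on the basis of earlier answers and auxiliary randomness. Its {\bf revealment} is the maximum, over $v$, of the probability that it reads $v$. The following is the theorem of Schramm and Steif~\cite{ss}, applied to $f-\EE[f]$.

\begin{proposition}\label{prop:ss}
If $f$ is determined by an algorithm with revealment $\delta$, then $W_j\le j\,\delta\,\sigma$ for all $j\ge1$.
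\end{proposition}

\section{Tessellations to triangulations}\label{sec:boards}

By general position we mean that no point of $R$ lies in four cells, no point of $\partial R$ in three, and no corner in two. The adjacency graph of the convex pieces into which the cells cut $R$ is then a board, whose bounded faces correspond to the points of $R$ where three cells meet. The sides of $R$ make it a quad, and $f$ indicates a horizontal blue crossing of $R$. From now on we work with general boards, and $V$ denotes the vertex set.

\subsection{Boards}

We shall often use the following consequence of planarity, which we call the {\bf crossing property}. If positions $a,b,c,d$ are met in this order during one turn around the boundary, coincidences allowed, then every walk from $a$ to $c$ shares a vertex with every walk from $b$ to $d$. We also use the Hex theorem: a quad has either a blue left--right crossing or a red top--bottom crossing, and not both.

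The next lemma will allow induction on the board.

\begin{lemma}\label{lem:sub}
Let $A$ be an arc of a board $D$. Let $U\subseteq V$ be non-empty, and suppose that every vertex of $U$ is joined to $A$ by a path within $U$. Then each component $D'$ of $D\setminus U$ is a board. The vertices of $D'$ that lie in $A$ or have a neighbour in $U$ are the vertices of an arc of $D'$.
\end{lemma}

\begin{proof}
Place a new vertex $a$ in the unbounded face and join it to the positions of $A$, in order. The result $D^+$ is a board. The set $U\cup\{a\}$ is connected and adjacent to every component of $D\setminus U$. So all of $D^+$ outside $D'$ lies in the unbounded face of $D'$, and $D'$ is a board.

Mark a position of $D'$ if an edge to $U\cup\{a\}$ leaves from it. An unmarked position is a corner of a face of $D^+$. This face is not a bounded triangle, as it would then be a bounded face of $D'$. Hence two unmarked positions can be joined through the unbounded face of $D^+$, while two marked positions can be joined through $U\cup\{a\}$. These curves do not cross, and run in the unbounded face of $D'$, so their endpoints do not interlace. The marked positions therefore form an arc.
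\end{proof}

\subsection{Walls}

Fix two connected sets of vertices $I$ and $J$, possibly overlapping. A {\bf separator} is a set of vertices that meets every path from $I$ to $J$, and a {\bf wall} is a separator that is minimal under inclusion. For a wall $Z$, let $\out(Z)$ be the set of vertices joined to $J$ by a path avoiding $Z$, and let $\cp(Z):=V\setminus\out(Z)$. Then $\cp(Z)$ contains $I\cup Z$. By minimality, $Z$ consists exactly of the vertices of $\cp(Z)$ that lie in $J$ or have a neighbour in $\out(Z)$. In particular, $\out(Z)$ determines $Z$.

\begin{lemma}\label{lem:wall}
Every wall is connected, and so is its cap. Any two disjoint walls can be named $Z$ and $Z'$ so that $Z'\cup\out(Z')\subseteq\out(Z)$.
\end{lemma}

\begin{proof}
Add a vertex $a$ adjacent to all of $I$ and a vertex $b$ adjacent to all of $J$. The cycle space of a board over $\mathbb F_2$ is spanned by triangles. This remains true after the addition, since $I$ and $J$ are connected. Suppose a wall $Z$ splits into non-empty parts $Z_1$ and $Z_2$ with no edge between them. Let $H$ be the component of $a$ off $Z$, and let $E_1$ be the set of edges between $H$ and $Z_1$. A triangle with an edge in $E_1$ has its third vertex in $H\cup Z_1$, and so has exactly two edges in $E_1$. Hence all paths from $a$ to $b$ use $E_1$ with the same parity. By minimality, every $z\in Z$ lies on such a path that meets $Z$ only at $z$. This path uses $E_1$ once if $z\in Z_1$, and never if $z\in Z_2$, which is a contradiction.

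The cap is connected because it is the union of $Z$ and some components of $D\setminus Z$.

Given disjoint walls, follow a path from $J$ to $I$, and let $Z'$ be the wall it meets first. Then $Z'$ meets $\out(Z)$, and so is contained in it. Now $\cp(Z)$ is connected, contains $I$ and avoids $Z'$, so it does not meet $\out(Z')$.
\end{proof}

Colour the board, and let $S\subseteq V$. We claim that if there are monochromatic walls avoiding $S$, then one of them is {\bf first}, meaning that its set $\out(\cdot)$ contains those of all the others. Suppose there is a red wall avoiding $S$. Let $N$ be the set of vertices $y$ joined to $I$ by a path whose vertices other than $y$ are blue or in $S$. The red vertices of $N\setminus S$ form a separator, and so contain a wall $Z^*$. Every red wall $Z$ avoiding $S$ has $Z^*\subseteq N\subseteq\cp(Z)$, and hence $\out(Z)\subseteq\out(Z^*)$. The same argument applies to blue walls, and Lemma~\ref{lem:wall} compares the two candidates. This proves the claim.

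Let $Z_1$ be the first monochromatic wall, and let $Z_{i+1}$ be the first one avoiding $\cp(Z_i)$. This gives a sequence $Z_1,\dots,Z_T$, of length $T=T(I,J)\ge0$. We note from the construction that
\begin{equation}\label{eq:first}
\text{every vertex of $Z_1$ has an arm to $I$ of the colour opposite to $Z_1$.}
\end{equation}

For $X\subseteq V$, let $d_X(I,J)$ be the least number of red vertices on a path from $I$ to $J$ that avoids $X$, with $d_X(I,J)=\infty$ if there is no such path. Write $d=d_\emptyset$, and write $I\lr J$ for the event $\{d(I,J)=0\}$ that there is a blue connection.

\begin{lemma}\label{lem:bin}
Reversing all colours in $\cp(Z_1)$ does not change the sets $Z_1,\dots,Z_T$. Under $\PP$, and given these sets, their colours are independent and uniform. The number of red ones equals $d(I,J)$.
\end{lemma}

\begin{proof}
Put $\cp(Z_0)=\emptyset$ and $\out(Z_0)=V$, and call $\cp(Z_i)\setminus\cp(Z_{i-1})$ the $i$th layer. A given nested sequence of walls is the one constructed above if and only if each $Z_i$ is the unique monochromatic wall in its layer, and $\out(Z_T)$ contains none. This condition is preserved when the colours in any one layer are reversed. The first two claims follow.

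Since the $Z_i$ are disjoint, at most $d(I,J)$ of them are red. Conversely, for $1\le j\le d(I,J)$, the red vertices $y$ with $d(I,y)=j$ form a separator. So there are $d(I,J)$ disjoint red walls $Y_j$, which by Lemma~\ref{lem:wall} we may order so that $Y_{j+1}\subseteq\out(Y_j)$. Suppose that $Y_j\subseteq\out(Z_i)$. Then $Z_{i+1}$ exists and $\out(Y_j)\subseteq\out(Z_{i+1})$, so $Y_{j+1}$, if it exists, lies in $\out(Z_{i+1})$. If $Z_{i+1}$ is blue, then it is disjoint from $Y_j$, and Lemma~\ref{lem:wall} shows that $Y_j$ itself lies in $\out(Z_{i+1})$. Hence the sequence cannot end before it contains $d(I,J)$ red walls.
\end{proof}

By symmetry between the colours, $T$ is the sum of $d(I,J)$ and its blue counterpart. So $T$ is the largest number of disjoint monochromatic separators, and it can only increase when $I$ shrinks. We also obtain
\begin{equation}\label{eq:bin}
\PP[I\lr J\mid T]=2^{-T}.
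\end{equation}

\section{Separation of boundary arcs}\label{sec:sep}

Call two arcs disjoint if they have no position in common. Many disjoint arcs may be well connected to each other, for instance through the hub of a wheel. We now show that this cannot survive the removal of one suitably chosen vertex. It is important that this vertex does not depend on the colouring.

\begin{proposition}\label{prop:sep}
For every $s\ge1$ there is $K$ with the following property. Among any $K$ disjoint arcs of any board there are two, $I'$ and $I''$, for which some $X\subseteq V$ with $|X|\le1$ satisfies
$$
\PP[d_X(I',I'')\ge s]\ge1/2.
$$
\end{proposition}

\begin{proof}
Choose $t_0$ so that $t_0$ fair coins show at least $s$ heads with probability at least $3/4$, and set $\epsilon=2^{-t_0-2}$. If two of the arcs are connected with probability at most $\epsilon$, then $\PP[T\le t_0]\le1/4$ by~\eqref{eq:bin}. Lemma~\ref{lem:bin} then gives the result with $X=\emptyset$. So we may assume that any two of the arcs are connected with probability at least $\epsilon$.

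Set $N=4s+1$. Choose a multiple $n$ of four, and then $t$ and $\delta>0$, such that
\begin{gather*}
(1-\epsilon)^{n/2}\le\epsilon/8,\qquad n/2-4\ge N+2N\log(2/\epsilon),\\
2^{-t}\le\epsilon/8,\qquad(2n+2^{t+1}n+n^2)\,\delta\le\epsilon/4.
\end{gather*}
Let $K=n^M+3$, where $M>1/\delta$ is an integer. Denote the arcs by $I_1,\dots,I_K$, in cyclic order, and write $F=I_K$.

\medskip

\emph{Step 1: Arcs with nearly equal connection probabilities.} A block of consecutive arcs among $I_2,\dots,I_{K-2}$ spans an arc, and we consider the probability that this arc is connected to $F$. Start with the full block, and split it into $n$ equal blocks. If the probability drops by more than $\delta$ for one of them, pass to that block and repeat. This cannot happen $M$ times. We thus find an arc $I$ with disjoint sub-arcs $J_1,\dots,J_n$, in this order, each containing one of the original arcs, such that
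\begin{equation}\label{eq:plateau}
\PP[I\lr F]-\PP[J_j\lr F]\le\delta\quad\text{for all }j.
\end{equation}
A red path from $I_1$ to $I_{K-1}$ prevents $I\lr F$. Hence $\epsilon\le\PP[I\lr F]\le1-\epsilon$.

\medskip

\emph{Step 2: The first walls intersect.} Write $T=T(I,F)$ and $T_j=T(J_j,F)\ge T$. When $T_j\ge1$, let $\Gamma_j$ be the first monochromatic wall between $J_j$ and $F$. We remove five exceptional events from $\{I\lr F\}$.
\begin{enumerate}[(i)]
\item For some $j$ and some colour, $I$ is joined to $F$ in that colour but $J_j$ is not. This has probability at most $2n\delta$.
\item $T>t$. By~\eqref{eq:bin}, this part of $\{I\lr F\}$ has probability at most $2^{-t}$.
\item $T\le t$, and $T_j>T$ for some $j$. By~\eqref{eq:bin} and~\eqref{eq:plateau} we have $\EE[2^{-T}-2^{-T_j}]\le\delta$, so this has probability at most $2^{t+1}n\delta$.
\item $T=0$, and (i) does not occur. Then every $J_j$ is joined to $F$ in both colours. By the crossing property, the red paths force the blue paths from $J_1,J_3,\dots,J_{n-1}$ to be disjoint. By~\eqref{eq:bkr}, this has probability at most $(1-\epsilon)^{n/2}$.
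\item For some $j\ne l$, both $J_j\lr F$ and $J_l\lr F$, and the walls $\Gamma_j$ and $\Gamma_l$ exist and have disjoint caps. We claim that this has probability at most $n^2\delta$.
\end{enumerate}
To bound (v), note that both walls are blue. Follow a blue path from $F$ to $J_j$ until it first enters one of the two caps. It does so at a vertex of the corresponding wall; say this is $\Gamma_j$, the other case being symmetric. The wall $\Gamma_j$ is connected, and a blue path joins it to $J_j$ within its cap. So $J_j$ is joined to $F$ by a blue path avoiding $\cp(\Gamma_l)$. After reversing the colours in $\cp(\Gamma_l)$ we thus have $I\lr F$ but not $J_l\lr F$. By Lemma~\ref{lem:bin} this reversal is an involution, and so preserves $\PP$. Each ordered pair $(j,l)$ therefore contributes at most $\delta$.

Let $\mathcal E$ be what remains of $\{I\lr F\}$, so that $\PP[\mathcal E]\ge\epsilon/2$. On $\mathcal E$ we have $J_j\lr F$ and $T_j=T\ge1$ for every $j$, and the walls $\Gamma_j$ are blue. We claim that they intersect pairwise.

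Suppose that $\Gamma_j$ and $\Gamma_l$ are disjoint. If $\Gamma_l\subseteq\out(\Gamma_j)$ and $\Gamma_j\subseteq\out(\Gamma_l)$, then the connected set $\cp(\Gamma_j)$ avoids $\Gamma_l$ and meets $\out(\Gamma_l)$. So the caps are disjoint, which (v) excludes. Otherwise, as walls are connected, we have for instance $\Gamma_l\subseteq\cp(\Gamma_j)\setminus\Gamma_j$. Then each of the $T_j$ successive walls for $J_j$ is disjoint from $\Gamma_l$ and separates $\Gamma_l$, and hence $J_l$, from $F$. This gives $T_l\ge T_j+1$, a contradiction.

\medskip

\emph{Step 3: A vertex with many arms.} We stay on $\mathcal E$. No two of the even arcs $J_2,J_4,\dots,J_n$ are joined by a red path, since an odd arc between them has a blue connection to $F$. For even $j\le n/2$, pick $w_j\in\Gamma_j\cap\Gamma_{j+n/2}$. By~\eqref{eq:first}, there is a walk from $J_j$ to $J_{j+n/2}$ that is red except at the blue vertex $w_j$. Any two of these walks meet, by the crossing property, and they cannot meet at a red vertex. So all the $w_j$ coincide. We have found a blue vertex with red arms to all even arcs, and these arms share no other vertex.

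\medskip

\emph{Step 4: A deterministic vertex with many arms.} Let $\mathcal U_w$ be the event that $w$ is blue and has red arms to $J_2,J_4,J_6$ and $J_8$, and that no two of these four arcs are joined by a red path. If $\mathcal U_w$ and $\mathcal U_{w'}$ both occur, then the walk from $J_2$ to $J_6$ through $w$ meets the walk from $J_4$ to $J_8$ through $w'$, which forces $w=w'$. So $\sum_w\PP[\mathcal U_w]\le1$.

The event $\mathcal U_w$ is witnessed by the four arms together with the set of all blue vertices. Step~3 and~\eqref{eq:bkr} therefore give
$$
\epsilon/2\le\sum_w\PP[\mathcal U_w]\prod_{j=10,12,\dots,n}\alpha(w,J_j).
$$
Fix $w$ for which the product is at least $\epsilon/2$. At most $2N\log(2/\epsilon)$ of its factors are smaller than $1-1/(2N)$. Hence we can select $N$ of the arcs $J_j$, denoted in order by $L_{-2s},\dots,L_{2s}$, with $\alpha(w,L_i)\ge1-1/(2N)$ for all $i$.

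With probability at least $1/2$, the vertex $w$ has a red arm to $L_i$ for all odd $i$ and a blue arm to $L_i$ for all even $i$. The red arms then meet only at $w$. Indeed, a red path from $L_i$ to $L_{i'}$ avoiding $w$, with $i<i'$ odd, would have to meet the blue arm to $L_{i+1}$ or the one to $L_{2s}$. For each $i=1,3,\dots,2s-1$, every path from $L_0$ to $F$ meets the red arm to $L_{-i}$ or the one to $L_i$. So $d_{\{w\}}(L_0,F)\ge s$. As $L_0$ contains one of the original arcs, the proof is complete.
\end{proof}

\section{From one arm to many}\label{sec:many}

Fix $k\ge1$, a board $D$, an arc $A$ and a vertex $v$. A {\bf cut} is a subset of $V\setminus\{v\}$ that meets every path from $v$ to $A$. Minimal cuts are walls between $\{v\}$ and $A$, and so are connected. For $X\subseteq V$, let
$$
E_X:=\{\text{every cut that avoids $X$ contains at least $k$ red vertices}\}.
$$
By Menger's theorem, $E_X$ says that there are $k$ paths from $v$ to $A$ which, outside $X\cup\{v\}$, are red and disjoint. Define
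$$
h=h(D,A,v):=\max_{X\subseteq V}\,2^{-|X|}\,\PP[E_X].
$$
The following proposition is our substitute for RSW theory.

\begin{proposition}\label{prop:many}
There are $c_1>0$ and $b<\infty$, depending only on $k$, such that for every board $D$, arc $A$ and vertex $v$,
$$
h(D,A,v)\ge c_1\,\alpha(v,A)^b.
$$
\end{proposition}

\subsection{Cheap sets}

For $U,X\subseteq V$, let $G_X(U)$ be the event that every connected cut that avoids $X$ and meets $U$ contains at least $k$ red vertices. We call $U$ {\bf $X$-cheap} if $\PP[G_X(U)]\ge1/8$. The empty set is $X$-cheap, and so is every subset of $U\cup X$ when $U$ is $X$-cheap. Like $E_X$, the event $G_X(U)$ is preserved when vertices are turned red.

For an arc $I$, let $N_X(I)$ be the set of vertices that have a blue arm to $I$ in $D\setminus X$. These are the vertices one reveals when exploring the blue clusters of $I$ in $D\setminus X$. Write $N(I)=N_\emptyset(I)$. Let $K$ be given by Proposition~\ref{prop:sep} with $s=2k+1$.

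\begin{lemma}\label{lem:cover}
The arc $A$ is a union of at most $2K$ arcs $I_j$, for each of which there is $X_j\subseteq V$ with $|X_j|\le1$ and
$$
\PP[N(I_j)\text{ is $X_j$-cheap}]\ge1/16.
$$
\end{lemma}

\begin{proof}
Let $B_X(I):=\{y:d_X(I,y)\le k\}$. Call an arc $I\subseteq A$ \emph{good} if there is $X$, with $|X|\le1$, such that with probability at least $1/4$ some path from $v$ to $A$ avoids $B_X(I)$. A single position is good: take $X$ to be its vertex, so that $B_X(I)$ is empty.

Any $K$ disjoint sub-arcs of $A$ include a good one. To see this, take $I'$, $I''$ and $X$ from Proposition~\ref{prop:sep}. With probability at least $1/2$, the sets $B_X(I')$ and $B_X(I'')$ are disjoint. Follow any path from $v$ to $A$. If it enters one of these sets, continue from its first entry, within that set, to the corresponding arc. This gives a path from $v$ to $A$ that avoids at least one of the two sets. So $I'$ or $I''$ is good.

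Now repeatedly remove from $A$ its shortest initial arc that is not good. This can be done fewer than $K$ times, and the remainder is good or empty. Each removed arc consists of a good arc and a single position. So $A$ is a union of at most $2K$ good arcs.

It remains to prove the estimate for a good arc $I$, with its set $X$. Put $N=N_X(I)$. Suppose that a connected cut $Z$ avoids $X$, meets $N$, and has fewer than $k$ red vertices outside $N$. From any vertex of $Z$ we may walk within $Z$ until we reach $N$, and then along a blue arm to $I$. This shows that $Z\subseteq B_X(I)$, so that no path from $v$ to $A$ avoids $B_X(I)$. Hence, with probability at least $1/4$, there is no such cut.

Given $N=U$, the colours outside $U$ are independent and uniform. The conditional probability that there is no such cut is therefore at most $\PP[G_X(U)]$. Consequently,
$$
1/4\le\PP[N\text{ is $X$-cheap}]+1/8.
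$$
With probability at least $1/2$, independently of $N$, the set $X$ contains no blue vertex. In that case $N(I)\subseteq N\cup X$, and the lemma follows.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Proposition~\ref{prop:many}]
Let $c_1=32^{-2K}$ and $c_2=16^{-2K}$, and define $b$ by $(1-c_2)^b=c_1$. We use induction on the number of vertices. There is nothing to prove if $h\ge c_1$. This covers the case $v\in A$, where there are no cuts, and so starts the induction. Assume from now on that $h<c_1$.

Take $I_j$ and $X_j$ from Lemma~\ref{lem:cover}. For each $j$ in turn, explore $N(I_j)$ one vertex at a time. That is, repeatedly reveal a new vertex that lies in $I_j$ or is adjacent to a blue vertex found in this run. Abort the run as soon as the set it has revealed fails to be $X_j$-cheap. Let $U_j$ be the set revealed by the $j$th run, and let $U=\bigcup_jU_j$. This set is non-empty, and each of its vertices is joined to $A$ within $U$.

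The $j$th run is completed if and only if $N(I_j)$ is $X_j$-cheap. These events are preserved when vertices are turned red. By Harris' inequality and Lemma~\ref{lem:cover},
\begin{equation}\label{eq:complete}
\PP[\text{all runs are completed}]\ge c_2.
\end{equation}

Fix any possible outcome of the exploration. We use it only to define deterministic sets; the events $E$ and $G$ below refer to a fresh colouring of the whole board. Let $X$ consist of the sets $X_j$ and the last vertex of each aborted run. Then $|X|\le4K$, and every $U_j$ is $X$-cheap. By Harris' inequality,
\begin{equation}\label{eq:cost}
2^{-|X|}\,\PP[G_X(U)]\ge2^{-4K}8^{-2K}=c_1.
\end{equation}
If $v\in U$, then every cut meets $U$. Since minimal cuts are connected, this gives $G_X(U)\subseteq E_X$, contradicting $h<c_1$. So $v\notin U$. Let $D'$ be the component of $v$ in $D\setminus U$, and let $A'$ be its arc from Lemma~\ref{lem:sub}. We claim that
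\begin{equation}\label{eq:step}
h\ge c_1\,h(D',A',v).
\end{equation}
Let $X'$ attain the maximum in $h(D',A',v)$, and let $E'_{X'}$ be the corresponding event. Suppose that $G_X(U)\cap E'_{X'}$ occurs, and let $Z$ be a minimal cut in $D$ avoiding $X\cup X'$. If $Z$ meets $U$, then it has at least $k$ red vertices. If not, note that every path in $D'$ from $v$ to $A'$ either ends in $A$ or can be continued to $A$ through $U$. So $Z\cap D'$ is a cut in $D'$, and again $Z$ has at least $k$ red vertices. Thus $E_{X\cup X'}$ occurs, and~\eqref{eq:step} follows from~\eqref{eq:cost} and Harris' inequality.

We return to the explored colouring. If all runs are completed, then $U=N(A)$. As $v\notin U$, there is then no blue arm from $v$ to $A$. For any other outcome, a blue arm from $v$ to $A$, stopped at its first visit to $A'$, is a blue arm in $D'$. Given the outcome, the colours in $D'$ are independent and uniform. By the induction hypothesis and~\eqref{eq:step}, such an arm has conditional probability at most $(h/c_1^2)^{1/b}$. Together with~\eqref{eq:complete}, this gives
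$$
\alpha(v,A)\le(1-c_2)\,(h/c_1^2)^{1/b}=(h/c_1)^{1/b},
$$
as required.
\end{proof}

\section{An algorithm for every board}\label{sec:alg}

We now fix a quad with sides $A_{\rm top}$, $A_{\rm left}$, $A_{\rm bot}$ and $A_{\rm right}$. Let $\pi:=\PP[f=1]\in(0,1)$, so that $\sigma=\pi(1-\pi)$.

\subsection{The algorithm}

We first recall the exploration path. Attach an outer vertex to each side, blue for left and right and red for top and bottom, and join consecutive outer vertices. Starting between the left and the bottom outer vertex, follow the interface between the colours from triangle to triangle, revealing the third vertex of each. Stop upon meeting the right or the top outer vertex; then $f=1$ or $f=0$, respectively. Every revealed vertex has a blue arm to the left side and a red arm to the bottom side. One may equally start between left and top.

We use the algorithm of Schramm and Steif~\cite{ss}, which starts from a random boundary point. On a general board the uniform distribution is of no use, and we let percolation itself supply the law of the starting point. Number the positions of the left side $0,\dots,\ell$, from top to bottom. Let $\mu$ be the law, under $\PP[\,\cdot\mid f=1]$, of the first of these positions from which a blue path leads to the right side. For $0\le t\le\ell$, define the arcs
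$$
P_t:=A_{\rm top}\cup[0,t]\qquad\text{and}\qquad Q_t:=[t,\ell]\cup A_{\rm bot}.
$$

\begin{algo}\label{alg}\leavevmode
\begin{enumerate}[1.]
\item Choose $t$ according to $\mu$, independently of the colouring.
\item Decide whether $[0,t]\lr A_{\rm right}$, using the exploration path from position $t$ in the quad with left side $[0,t]$ and bottom side $Q_t$.
\item Decide whether $[t,\ell]\lr A_{\rm right}$, using the exploration path from position $t$ in the quad with left side $[t,\ell]$ and top side $P_t$.
\item Return 1 if either connection exists, and 0 otherwise.
\end{enumerate}
\end{algo}

This algorithm determines $f$. A vertex revealed in Step~2 or Step~3 has arms, of colours prescribed by the step, to each of $A_{\rm left}$, $P_t$ and $Q_t$. Hence
\begin{equation}\label{eq:query}
\PP[v\text{ is revealed}\mid t]\le2\min\{\alpha(v,A_{\rm left}),\,\alpha(v,P_t),\,\alpha(v,Q_t)\}.
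\end{equation}

\subsection{One-arm estimates}

\begin{proof}[Proof of Theorem~\ref{thm:arm}]
Apply Proposition~\ref{prop:many}, with $k=4$, to $v$ and each side $A_i$. This gives sets $X_i$ and corresponding events $E^i_{X_i}$. Let $X=\{v\}\cup\bigcup_iX_i$ and $E=\bigcap_iE^i_{X_i}$. By Harris' inequality,
\begin{equation}\label{eq:four}
2^{-|X|}\,\PP[E]\ge\tfrac12\,c_1^4\prod_{i=1}^4\alpha(v,A_i)^b.
\end{equation}

Consider the network formed by $X$ and the red vertices. Give the vertices of $X$ infinite capacity, and the others capacity one. Add four sinks of capacity one, the $i$th adjacent to the vertices of $A_i$ in the network. Suppose we remove at most three vertices of capacity one. Some sink remains, say the $i$th. On $E$, the removed red vertices and the blue vertices outside $X$ do not together form a cut between $v$ and $A_i$, so $v$ is still joined to that sink. By the max-flow min-cut theorem there are four paths, one from $v$ to each side, which outside $X$ are red and disjoint.

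Let $F$ be the event that some top--bottom crossing is red outside $X$, and let $G$ be the same event for left--right crossings. We have shown that $E\subseteq F\,\square\,G$. So $\PP[E]\le\PP[F\cap\overline G]$, by~\eqref{eq:flip}.

The event $F\cap\overline G$ depends only on the colours outside $X$. When it occurs, $f=0$ if all of $X$ is red, and $f=1$ if all of $X$ is blue. So for some colouring of $X$, some vertex of $X$ is pivotal. It follows that
$$
|X|\,m\ge\sum_{x\in X}\Inf_x(f)\ge2^{-|X|}\,\PP[E].
$$
Hence $m\ge4^{-|X|}\,\PP[E]\ge(2^{-|X|}\,\PP[E])^2$, and~\eqref{eq:four} completes the proof.
\end{proof}

By the Hex theorem and symmetry between the colours, a blue top--bottom crossing has probability $1-\pi$. If there is one, and $v$ is blue with blue arms to the left and right sides, then $v$ has blue arms to all four sides. By Harris' inequality, both $\alpha(v,A_{\rm top})$ and $\alpha(v,A_{\rm bot})$ are thus at least $\frac12(1-\pi)\,\alpha(v,A_{\rm left})\,\alpha(v,A_{\rm right})$. Theorem~\ref{thm:arm} now gives, for every $v$,
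\begin{equation}\label{eq:lr}
\alpha(v,A_{\rm left})\,\alpha(v,A_{\rm right})\le\frac{C\,m^c}{1-\pi}.
\end{equation}

\subsection{Bounding the revealment}

\begin{proposition}\label{prop:rev}
Algorithm~\ref{alg} has revealment at most $C\,m^c\,\sigma^{-1/4}$.
\end{proposition}

\begin{proof}
Suppose that $v$ is revealed with probability $4\rho>0$. By~\eqref{eq:query} we have $\alpha(v,A_{\rm left})\ge\rho$, and the set
$$
\{t:\alpha(v,P_t)\ge\rho\text{ and }\alpha(v,Q_t)\ge\rho\}
$$
has $\mu$-measure at least $2\rho$. Let $t_1$ and $t_2$ be its smallest and largest elements. By the definition of $\mu$,
$$
\PP\big[[t_1,t_2]\lr A_{\rm right}\big]\ge2\rho\pi.
$$
Suppose that this connection occurs, that $v$ is blue, and that $v$ has blue arms to $P_{t_1}$ and $Q_{t_2}$. By the crossing property, the connection meets one of the two arms, so $v$ has a blue arm to the right side. Harris' inequality gives $\alpha(v,A_{\rm right})\ge\rho^3\pi$. By~\eqref{eq:lr} we conclude that $\rho^4\sigma\le C\,m^c$.
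\end{proof}

\section{Noise sensitivity and sharp thresholds}\label{sec:ns}

Let $\delta$ denote the revealment of Algorithm~\ref{alg}.

\begin{proof}[Proof of Theorem~\ref{thm:ns}]
By~\eqref{eq:fourier} and Proposition~\ref{prop:ss},
$$
\mathcal C_\epsilon(f)\le\delta\sigma\sum_{j\ge1}j(1-\epsilon)^j\le\delta\sigma\epsilon^{-2}.
$$
Proposition~\ref{prop:rev} gives $\delta\sigma\le C\,m^c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tw}]
By Proposition~\ref{prop:ss}, the levels $1\le j\le(2\delta)^{-1/2}$ carry total weight at most $\sigma/2$. Hence, by~\eqref{eq:fourier} and Proposition~\ref{prop:rev},
$$
\sum_v\Inf_v(f)\ge2\sigma(2\delta)^{-1/2}\ge c\,\sigma^{9/8}m^{-c},
$$
which implies the first statement.

For the second, let $\xi$ have law $\PP_{1/2-s}$. Obtain $\omega$ from $\xi$ by turning each red vertex blue, independently, with probability $2s/(1+2s)$. Obtain $\omega'$ from $\xi$ in the same way, independently of $\omega$. Both have law $\PP$, and they differ at a given vertex with probability $2s/(1+2s)$. So $(\omega,\omega')$ has the law of $(\omega,\omega^\epsilon)$, where $\epsilon=4s/(1+2s)\in[2s,1]$. Since $\EE[f(\omega)\mid\xi]=1$ whenever $f(\xi)=1$,
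$$
\mathcal C_\epsilon(f)=\var\big(\EE[f(\omega)\mid\xi]\big)\ge(1-\pi)^2\,\PP_{1/2-s}[f=1].
$$
Interchanging the colours gives $\mathcal C_\epsilon(f)\ge\pi^2\,\PP_{1/2+s}[f=0]$. As $\pi$ and $1-\pi$ are both at least $\sigma$, the statement follows from Theorem~\ref{thm:ns}.
\end{proof}

\section{Disjoint crossings}\label{sec:disj}

We end by showing that the exceptional set in Proposition~\ref{prop:many} is not needed for crossings of a quad with small influences.

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Join a new vertex $v$ to all positions of the right side. In the resulting board, $\alpha(v,A_{\rm left})=\pi$. Apply Proposition~\ref{prop:many} with the colours interchanged, and put $\kappa=c_1\pi^b$. We obtain a set $X$ of vertices of the quad, with $2^{|X|}\le1/\kappa$, such that with probability at least $\kappa$ there are $k$ crossings which outside $X$ are blue and disjoint.

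If none of these crossings meets $X$, then they are vertex-disjoint blue crossings. Otherwise some $x\in X$ lies on a crossing that is blue outside $X$. This last event does not depend on the colours in $X$. When it occurs and all of $X$ is blue, $x$ has blue arms to the left and right sides. By~\eqref{eq:lr}, its probability is therefore at most
$$
2^{|X|}\sum_{x\in X}\min\{\alpha(x,A_{\rm left}),\,\alpha(x,A_{\rm right})\}\le C\,\kappa^{-2}\,m^c\,\sigma^{-1/2}.
$$
Since $\sigma\le\min\{\pi,1/4\}$, we have $\kappa\ge\sigma^{C_k}$ and $C\kappa^{-2}\sigma^{-1/2}\le\sigma^{-C_k}$ for $C_k$ large enough. The theorem follows.
\end{proof}

\end{document}
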